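\documentclass[12pt,fleqn]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}
\swapnumbers
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\so}{{\mathbb S}^1}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dls}{\deg_{\mathrm{LS}}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
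\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}

\title{Ginzburg-Landau critical points of every prescribed degree in simply connected Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the energy $E_\ve(u)=\frac12\int_\Om|\na u|^2+\frac1{4\ve^2}\int_\Om(1-|u|^2)^2$ among complex maps which are unimodular on the boundary of a bounded simply connected Lipschitz domain $\Om\subset\R^2$. For every such $\Om$ and every integer $d\ne0$, we prove that $E_\ve$ has a critical point of boundary degree $d$ as soon as $\ve$ is small. No nondegeneracy is assumed. The result was known for $d=\pm1$ in smooth domains; for $|d|\ge2$, the available theorems were conditional. The proof consists in computing the Leray-Schauder degree of the solutions without vortices near the boundary, at each quantized level of the potential energy.
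\end{abstract}

\section{Introduction}

Let $\Om$ be a bounded simply connected Lipschitz domain of the plane. Given $d\in\Z$, we set
\[
\mathcal E_d=\{u\in H^1(\Om;\C);\ |u|=1\text{ on }\p\Om,\ \deg(u,\p\Om)=d\},
\]
and we look for critical points in $\mathcal E_d$ of
\[
E_\ve(u)=\frac12\int_\Om|\na u|^2+\frac1{4\ve^2}\int_\Om(1-|u|^2)^2 .
\]
These are the solutions of degree $d$ of the semi-stiff problem
\begin{equation}\label{GL}
\begin{cases}
-\Delta u=\ve^{-2}(1-|u|^2)u&\text{in }\Om\\
|u|=1,\quad u\wedge\p_\nu u=0&\text{on }\p\Om,
\end{cases}
\end{equation}
where the last condition means that $\int_\Om(u\wedge\na u)\cdot\na\zeta=0$ for each $\zeta\in H^1(\Om;\R)$. The solutions obtained below are continuous in $\overline\Om$, so their degree is the ordinary winding number.

In smooth multiply connected domains, local minimizers with arbitrary degrees exist for small $\ve$ \cite{br,ds}. Much less is known in the simply connected case. There, the infimum of $E_\ve$ in $\mathcal E_d$ is not attained unless $d=0$, and a minimax argument gives a critical point of degree one for large $\ve$ \cite{bmrs}. The study of small $\ve$ was initiated by Lamy and Mironescu \cite{lm}. Building on \cite{pr}, they obtained critical points of degree $d$ in $C^{1,\beta}$ domains which carry a critical configuration of vortices of degrees $\pm1$, of total degree $d$, satisfying two nondegeneracy conditions. For $d=1$, they showed that these conditions hold in a dense open set of domains. Rodiac \cite{rodiac}, adapting the reduction of \cite{dkm}, replaced nondegeneracy by the existence of a $C^1$-stable critical set of the renormalized energy $\widehat W$ of \cite{lr}, again with vortices of degrees $\pm1$. This gives nonconstant solutions in every smooth simply connected domain when $d\in\{-1,0,1\}$.

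When $|d|\ge2$, the difficulty with these constructions, pointed out at the end of \cite{lm}, is to find a configuration to start from. The obvious candidate, made of $d$ vortices of degree one, is never critical in a smooth convex domain \cite{gt}. In the disc, more than $d^2$ vortices of degrees $\pm1$ would be required (Remark \ref{rdisc}). One could instead try to glue in a single vortex of degree $d$, but this calls for the nondegeneracy of the radial vortex, a delicate question recently settled for degrees $2$ and $3$ in \cite{dlmwy}.

Our main result is that no assumption is needed.

\begin{theorem}\label{main}
Let $\Om\subset\R^2$ be a bounded simply connected Lipschitz domain, and let $d\in\Z\setminus\{0\}$. Then there exists $\ve_0=\ve_0(\Om,d)>0$ such that $E_\ve$ has a critical point $u_\ve\in\mathcal E_d\cap C(\overline\Om)$ for every $\ve\in(0,\ve_0)$.
\end{theorem}

As in \cite{lm,rodiac}, the vortices of these solutions remain far from $\p\Om$. Their behavior is described by the next result; the definitions of $\widehat W$ and of the canonical map are recalled in Section \ref{stransport}.

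\begin{theorem}\label{asym}
The maps $u_\ve$ in Theorem \ref{main} may be chosen such that, as $\ve\to0$, we have $|u_\ve|\to1$ uniformly outside a compact subset of $\Om$, and
\[
\frac1{\ve^2}\int_\Om(1-|u_\ve|^2)^2\to2\pi d^2 .
\]
Moreover, every sequence $\ve_n\to0$ has a subsequence for which the following holds. There are nonzero integers $d_1,\dots,d_k$ satisfying
\[
\sum_jd_j=d,\qquad\sum_jd_j^2=d^2,
\]
and a critical point $(a_1,\dots,a_k)$ of the corresponding renormalized energy $\widehat W$, such that $u_{\ve_n}$ converges in $H^1_{loc}(\overline\Om\setminus\{a_1,\dots,a_k\})$ to the associated canonical map.
\end{theorem}

Let us describe the argument informally. We do not construct approximate solutions and we do not linearize. Instead, we deform $\Om$ into the disc and count solutions along the way. Since vortices may escape through the boundary, we count only the solutions such that $|u|>1/2$ in a fixed collar of the boundary, and such that
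\[
P(u):=\frac1{2\pi\ve^2}\int(1-|u|^2)^2\in\Big(L-\frac12,L+\frac12\Big),
\]
where $L$ is a given integer. For small $\ve$, no solution can enter or leave this set during the deformation. Indeed, $P(u)$ is close to the integer $\sum d_j^2$, and the limiting vortices, being in equilibrium, cannot reach a sufficiently thin collar. They are allowed to collide or to split. In the disc, rotation invariance implies that only the radial solutions contribute to the count. We find that the Leray-Schauder degree equals $1$ if $L=d^2$, and $0$ otherwise.

Several ingredients come from earlier work. The quantization of the potential energy goes back to \cite{bbh,bmr,cm}, and Sections \ref{sest} and \ref{squant} adapt ideas from \cite[Chapters VII and X]{bbh}. The stream function used there appears, for semi-stiff problems, in \cite{br}. The conformal transport of $\widehat W$ is taken from \cite{lm}. Combining quantization with a degree count is familiar for mean field equations \cite{li,cl}, where rotation invariance has also been used to evaluate the degree \cite{lin}. The formula for the degree of $\so$-equivariant maps is classical \cite{imv}.

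The paper is arranged as follows. Section \ref{stransport} introduces the deformation. In Section \ref{sconf}, we show that equilibria keep a uniform distance from the boundary; this is where the Lipschitz character of $\Om$ matters most. Sections \ref{sest} and \ref{squant} contain the a priori estimates. The degree is defined in Section \ref{sfix} and computed in Section \ref{srad}. The two theorems are proved in Section \ref{sproof}, and the equivariant degree formula in the Appendix.

\subsection*{Notation}
\begin{enumerate}
\item $\D(z,s)$ is the open disc of center $z$ and radius $s$, $\D_s=\D(0,s)$, $\D=\D_1$, $\so=\p\D$, and $\HH$ is the upper half-plane.
\item $u\wedge v=\im(\overline uv)$, $\na^\perp=(-\p_2,\p_1)$, $\p_z=(\p_1-i\p_2)/2$ and $\p_{\overline z}=(\p_1+i\p_2)/2$.
\item $\deg$ is the winding number, and $\dls(\Id-T,\mathcal U)$ is the Leray-Schauder degree of $\Id-T$ in $\mathcal U$ with respect to $0$.
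\item Since we may replace $u$ by $\overline u$, we assume from now on that $d\ge1$.
\end{enumerate}

\section{Transport onto the disc and deformation}\label{stransport}

Fix a conformal representation $f:\D\to\Om$. Since $\p\Om$ is a Jordan curve, $f$ extends to a homeomorphism of $\overline\D$ onto $\overline\Om$. Let $\ell$ be a holomorphic logarithm of $f'$. We will use the following classical properties; see \cite{kenig} for the case of graph domains.

\begin{lemma}\label{lip}
(i) For every $\zeta\in\so$, there is some $s>0$ such that the oscillation of $\im\ell$ in $\D\cap\D(\zeta,s)$ is strictly less than $\pi$.

(ii) We have $f'\in L^p(\D)$ for some $p>2$.
\end{lemma}

\begin{proof}
After a rotation, $\Om$ coincides near $f(\zeta)$ with the epigraph $\Om'$ of an $M$-Lipschitz function on $\R$, with $M>0$. Let $F:\HH\to\Om'$ be conformal, with $F(\infty)=\infty$. If $\im b>M|\re b|$ and $s>0$, then $g_s:=F^{-1}(F+sb)$ is a holomorphic self-map of $\HH$ whose iterates $g_{ns}$ tend to $\infty$. By Wolff's theorem, $\im g_s(\xi)\ge\im\xi$. Differentiating at $s=0$, we get $\im(b/F')\ge0$ for all such $b$, that is, $|\arg F'|\le\arctan M$.

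By Schwarz reflection, $g:=F^{-1}\circ f$ extends holomorphically near $\zeta$, with $g'(\zeta)\neq0$. Since $f'=(F'\circ g)g'$, we obtain (i). Next, let $\kappa:=\pi/(2\arctan M)>1$. The function $(F')^\kappa$ has nonnegative real part. By the Herglotz formula, it belongs to $L^s$ of every bounded subset of $\HH$, for all $s<2$. Thus $f'\in L^{\kappa s}$ near $\zeta$, and (ii) follows by compactness of $\so$.
\end{proof}

We next recall Meyers' theorem \cite{meyers}: if $s$ is sufficiently close to $2$, then for every measurable $\sigma:\D\to[1,4]$ we have
\begin{equation}\label{meyers}
\|h\|_{W^{1,s}(\D)}\le C\|\dv(\sigma\na h)\|_{W^{-1,s}(\D)},\quad\forall\,h\in W^{1,s}_0(\D),
\end{equation}
with $C$ independent of $\sigma$. We fix once and for all some $p\in(2,4)$ such that $f'\in L^p(\D)$ and such that \eqref{meyers} holds for $s=p$ and for the conjugate exponent $s=p'$. We set $q:=p/2\in(1,2)$. The embeddings
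\begin{equation}\label{emb}
W^{2,q}(\D)\hookrightarrow W^{1,p}(\D)\hookrightarrow C(\overline\D)
\end{equation}
are compact.

For $t\in[0,1]$, let
\[
m_t:=e^{t\ell},\qquad w_t:=|m_t|^2=|f'|^{2t}.
\]
Since $w_t\le1+|f'|^2$, the map $t\mapsto w_t$ is continuous into $L^q(\D)$. On compact subsets of $\D$, the $w_t$ are bounded from above and from below by positive constants independent of $t$. We will study the solutions $u\in W^{2,q}(\D;\C)$ of
\begin{equation}\label{Pt}
\begin{cases}
-\Delta u=\ve^{-2}w_t(1-|u|^2)u&\text{in }\D\\
|u|=1,\quad u\wedge\p_\nu u=0&\text{on }\so\\
\deg(u,\so)=d.
\end{cases}
\end{equation}
They are smooth in $\D$. For $t=0$, this is problem \eqref{GL} in the disc. If $u$ solves \eqref{Pt} with $t=1$, then $u\circ f^{-1}$ belongs to $\mathcal E_d\cap C(\overline\Om)$ and solves \eqref{GL}. (The weak boundary condition follows by conformal invariance for bounded test functions, and then by truncation for all of them.) We set
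\[
V_{\ve,t}(u):=\frac{w_t}{2\pi\ve^2}(1-|u|^2)^2,\qquad P_{\ve,t}(u):=\int_\D V_{\ve,t}(u).
\]

We now turn to the limiting objects. A \emph{configuration} consists of distinct points $a_1,\dots,a_k\in\D$ and of nonzero integers $d_1,\dots,d_k$. We associate with it the functions
\begin{equation}\label{BG}
B(z):=\prod_j\Big(\frac{z-a_j}{1-\overline{a_j}z}\Big)^{d_j},\qquad\Phi:=\log|B|,\qquad G:=\frac{B'}B=2\p_z\Phi .
\end{equation}
Thus $\Delta\Phi=2\pi\sum d_j\delta_{a_j}$ in $\D$ and $\Phi=0$ on $\so$. The \emph{canonical map} is $B/|B|$ in $\D$, and $(B/|B|)\circ f^{-1}$ in $\Om$; it is defined up to a constant factor in $\so$. Let
\[
\begin{aligned}
\widehat W_t(a):={}&-\pi\sum_{j\ne l}d_jd_l\log|a_j-a_l|+\pi\sum_{j,l}d_jd_l\log|1-\overline{a_j}a_l|\\
&+\pi t\sum_jd_j^2\log|f'(a_j)|.
\end{aligned}
\]
The renormalized energy of $\Om$ is given by $\widehat W(f(a_1),\dots,f(a_k))=\widehat W_1(a)$ \cite[Sections 3 and 4]{lm}. If we write $G=d_j/(z-a_j)+G_j$ near $a_j$, then
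\begin{equation}\label{gradW}
\frac{\p\widehat W_t}{\p a_j}=-\pi d_jG_j(a_j)+\frac\pi2td_j^2\ell'(a_j)=-\frac\pi2m_t(a_j)\Res_{a_j}\frac{G^2}{m_t}.
\end{equation}
We say that the configuration is \emph{$t$-balanced} if all the residues of $G^2/m_t$ in $\D$ vanish. By \eqref{gradW}, this amounts to $\na\widehat W_t(a)=0$.

\section{Balanced configurations stay away from the boundary}\label{sconf}

In the following result, no lower bound on the mutual distances of the points is assumed.

\begin{proposition}\label{conf}
For every $N$, there exists $r=r(f,N)\in(1/2,1)$ such that, for each $t\in[0,1]$, every $t$-balanced configuration with $\sum d_j^2\le N$ is contained in $\D_r$.
\end{proposition}

\begin{proof}
Otherwise, there are $t_n$-balanced configurations $(a_j^n,d_j)_{1\le j\le k}$, with $k$ and the $d_j$ independent of $n$, such that $a_1^n\to\zeta\in\so$. Let $G^n$ be the corresponding functions in \eqref{BG}.

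\step1 Blow-up.\\
Consider the conformal maps $\phi_n:\HH\to\D$ given by
\[
\phi_n(\xi):=\frac{a_1^n}{|a_1^n|}\,\frac{1+i\delta_n\xi}{1-i\delta_n\xi},\qquad\delta_n:=\frac{1-|a_1^n|}{1+|a_1^n|}\to0 .
\]
We have $\phi_n(i)=a_1^n$ and $\phi_n\to\zeta$ locally uniformly. Set $b_j^n:=\phi_n^{-1}(a_j^n)$ and
\[
\Gamma_n:=(G^n\circ\phi_n)\phi_n'=\sum_jd_j\Big(\frac1{\xi-b_j^n}-\frac1{\xi-\overline{b_j^n}}\Big),\qquad
\mu_n:=c_n(m_{t_n}\circ\phi_n)\phi_n',
\]
where the constant $c_n$ is such that $\mu_n(i)=1$. The form $(\Gamma_n^2/\mu_n)\,d\xi$ is a constant multiple of the pullback of $((G^n)^2/m_{t_n})\,dz$. Hence its residues in $\HH$ vanish.

We have
\[
\log\mu_n(\xi)=t_n\big[\ell(\phi_n(\xi))-\ell(\phi_n(i))\big]-2\log\frac{1-i\delta_n\xi}{1+\delta_n}.
\]
By Lemma \ref{lip} (i), there is some $\vartheta<\pi$ such that, on each compact subset of $\HH$, the oscillation of $\im\log\mu_n$ is at most $\vartheta+o(1)$. Since $\log\mu_n(i)=0$, a subsequence of $(\log\mu_n)$ converges locally uniformly. Multiplying all the $\mu_n$ by the same unimodular constant, we may thus assume that $\mu_n\to\mu$, where $\mu$ is holomorphic, has no zeros, and satisfies
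\begin{equation}\label{sector}
|\arg\mu|\le\vartheta/2<\pi/2\quad\text{in }\HH.
\end{equation}

We may also assume that each sequence $(b_j^n)_n$ converges in $\HH\cup\R\cup\{\infty\}$. Let $\mathcal B$ be the set of the limits which lie in $\HH$. Note that $i\in\mathcal B$. For $b\in\mathcal B$, let $D_b$ be the sum of the $d_j$ such that $b_j^n\to b$. The terms of $\Gamma_n$ for which the limit of $b_j^n$ is real or infinite tend to zero locally uniformly in $\HH$. Therefore
\[
\Gamma_n\to\Gamma:=\sum_{b\in\mathcal B}D_b\Big(\frac1{\xi-b}-\frac1{\xi-\overline b}\Big)\quad\text{locally uniformly in }\HH\setminus\mathcal B.
\]
Integrating over small circles, we see that the residues of $\Gamma^2/\mu$ in $\HH$ vanish.

\step2 We have $\Gamma\not\equiv0$.\\
Let $\Psi_n$ and $\Psi$ be the primitives of $\mu_n$ and $\mu$ which vanish at $i$. The principal part of $\Gamma_n^2/\mu_n$ at $b_j^n$ is $d_j^2\,\mu_n(b_j^n)^{-1}(\xi-b_j^n)^{-2}$, and so the residue of $\Psi_n\Gamma_n^2/\mu_n$ at this point is $d_j^2$. Similarly, the residue of $\Psi\Gamma^2/\mu$ at $b\in\mathcal B$ is $D_b^2$. Integrating over a small circle around $b$ and letting $n\to\infty$, we obtain
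\[
D_b^2=\sum_{j;\ b_j^n\to b}d_j^2\ge1 .
\]

\step3 Conclusion.\\
Let $g$ denote either $\mu$ or $1/\mu$. By \eqref{sector}, $\re g$ is a positive harmonic function and $|g|\le C\re g$. The Harnack inequality and the Poisson representation in the half-plane $\{\im\xi>s\}$ yield
\begin{equation}\label{poisson}
|g(\xi)|\le C\,\frac{1+|\xi|^2}{\im\xi},\qquad\int_\R\frac{|g(x+is)|}{1+x^2}\,dx\le C\re g(i+is)\le C',
\end{equation}
for $\xi\in\HH$ and $0<s<1$. Away from the poles, we have $|\Gamma(\xi)|\le C(1+|\xi|)^{-2}$ and $|\Gamma'(\xi)|\le C(1+|\xi|)^{-3}$. Fix a small $s>0$. Then $\Gamma^2/\mu=O(|\xi|^{-2})$ at infinity in $\{\im\xi\ge s\}$, and the residue theorem gives
\[
\int_\R\frac{\Gamma^2(x+is)}{\mu(x+is)}\,dx=0 .
\]
Since $\Gamma$ is purely imaginary on $\R$, we have $\Gamma^2(x+is)=-|\Gamma(x)|^2+O\big(s(1+|x|)^{-5}\big)$. Taking real parts and using \eqref{poisson}, we find that
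\[
\int_\R\frac{|\Gamma(x)|^2}{|\mu(x+is)|}\,dx\le C\int_\R|\Gamma(x)|^2\re\frac1{\mu(x+is)}\,dx\le Cs .
\]
By the Cauchy-Schwarz inequality and \eqref{poisson} again,
\[
\Big(\int_\R\frac{|\Gamma(x)|}{\sqrt{1+x^2}}\,dx\Big)^2\le\int_\R\frac{|\Gamma(x)|^2}{|\mu(x+is)|}\,dx\int_\R\frac{|\mu(x+is)|}{1+x^2}\,dx\le Cs .
\]
Letting $s\to0$, we see that the rational function $\Gamma$ vanishes on $\R$. This contradicts Step 2.
\end{proof}

\section{Estimates under a bound on the potential energy}\label{sest}

From now on, we fix an integer $N\ge d^2+1$, we let $r=r(f,N)$ be given by Proposition \ref{conf}, and we set $A:=\{z;\ r\le|z|\le1\}$. For $0<\ve\le1$ and $t\in[0,1]$, let
\[
\mathcal S_{\ve,t}:=\{u\text{ solution of \eqref{Pt}};\ |u|\ge1/2\text{ in }A,\ P_{\ve,t}(u)\le N\}.
\]
No bound on the Dirichlet energy is required. Unless otherwise indicated, the constants in this section do not depend on $\ve$, $t$ or $u\in\mathcal S_{\ve,t}$.

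\begin{lemma}\label{basic}
Let $u\in\mathcal S_{\ve,t}$. Then:

(i) $|u|\le1$ in $\D$ and, for each $s<1$, $|\na u|\le C(s)/\ve$ in $\D_s$.

(ii) If $|u(z)|<1/2$, then $\int_{\D(z,c_1\ve)}V_{\ve,t}(u)\ge c_2$, for some constants $c_1,c_2>0$.

(iii) The set $\{|u|<1/2\}$ has measure at most $C\ve^2$.
\end{lemma}

\begin{proof}
We have $\Delta|u|^2\ge2\ve^{-2}w_t(|u|^2-1)|u|^2$, so $|u|$ has no interior maximum larger than $1$. Hence $|u|\le1$, and $|\Delta u|\le C(s)\ve^{-2}$ in $\D_{(1+s)/2}$. The interior gradient estimate on discs of radius $(1-s)\ve/2$ completes the proof of (i).

The set $\{|u|<1/2\}$ is contained in $\D_r$. By (i), if $z$ is in this set and $c_1$ is small, then $|u|\le3/4$ in $\D(z,c_1\ve)\subset\D_{(1+r)/2}$. Since $w_t$ is bounded from below in $\D_{(1+r)/2}$, we obtain (ii). The same lower bound and the inequality $P_{\ve,t}(u)\le N$ give (iii).
\end{proof}

By \eqref{Pt}, the vector field $u\wedge\na u$ is divergence free and tangent to $\so$. We may therefore write
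\[
u\wedge\na u=\na^\perp h,\quad\text{with }h\in W^{1,p}_0(\D).
\]
Let $\rho:=|u|$, $\sigma:=\max(\rho,1/2)^{-2}\in[1,4]$ and $\widetilde u:=\sqrt\sigma\,u$. Then $\widetilde u\wedge\na\widetilde u=\sigma\na^\perp h$ and $\curl(\widetilde u\wedge\na\widetilde u)=2\p_1\widetilde u\wedge\p_2\widetilde u$. This Jacobian vanishes a.e.\ in the set $\{\rho\ge1/2\}$, where $|\widetilde u|=1$. Consequently,
\begin{equation}\label{eqh}
\dv(\sigma\na h)=J,\quad\text{where }J:=8\,(\p_1u\wedge\p_2u)\,\mathbf 1_{\{\rho<1/2\}}.
\end{equation}
In addition, if $D\subset\D$ is a disc and $\rho\ge1/2$ on $\p D$, then
\begin{equation}\label{Jdeg}
\int_DJ=2\pi\deg(u,\p D).
\end{equation}

\begin{lemma}\label{lh}
Let $u\in\mathcal S_{\ve,t}$. Then:

(i) $\|J\|_{L^1(\D)}+\|h\|_{W^{1,p'}(\D)}\le C$.

(ii) If $\rho\ge1/2$ in a relatively open set $O\subset\overline\D$, and if $K\subset O$ is compact, then $\|\na h\|_{L^p(K)}\le C(K,O)$.
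\end{lemma}

\begin{proof}
The bound on $J$ follows from Lemma \ref{basic} (i) and (iii). Since $p>2$, we have $L^1\hookrightarrow W^{-1,p'}$, and the bound on $h$ follows from \eqref{meyers}. In particular, $h$ is bounded in $L^2$.

In $O$ we have $J=0$, and $h$ vanishes on $\so$. By the Caccioppoli inequality, $h$ is bounded in $H^1_{loc}(O)$. If $\chi$ is smooth and compactly supported in $O$, it follows that
\[
\dv(\sigma\na(\chi h))=\dv(\sigma h\na\chi)+\sigma\na h\cdot\na\chi
\]
is bounded in $W^{-1,p}(\D)$. We conclude by applying \eqref{meyers} to $\chi h$.
\end{proof}

In a set $O$ as above, we have
\begin{equation}\label{gradu}
\na u=\frac u\rho\Big(\na\rho+\frac i\rho\na^\perp h\Big),
\end{equation}
and the function $\eta:=1-\rho\ge0$, which belongs to $W^{2,q}_{loc}(O)$, satisfies
\begin{equation}\label{eqeta}
-\Delta\eta+\frac{w_t}{\ve^2}\rho(1+\rho)\eta=\frac{|\na h|^2}{\rho^3}\ \text{ in }O\cap\D,\qquad\eta=0\ \text{ on }\so .
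\end{equation}

\begin{lemma}\label{fixedeps}
We have $\|u\|_{W^{1,p}(\D)}\le C(\ve)$ for every $t\in[0,1]$ and $u\in\mathcal S_{\ve,t}$.
\end{lemma}

\begin{proof}
Take $O=\{r<|z|\le1\}$. By Lemma \ref{lh} (ii) and \eqref{eqeta}, $\Delta\eta$ is bounded in $L^q_{loc}(O)$ for fixed $\ve$. Hence $\eta$ is bounded in $W^{2,q}_{loc}(O)$, and so in $W^{1,p}_{loc}(O)$. By \eqref{gradu}, $\na u$ is bounded in $L^p$ near $\so$. Away from $\so$, we use Lemma \ref{basic} (i).
\end{proof}

\section{The potential energy is quantized}\label{squant}

\begin{proposition}\label{quant}
Let $\ve_n\to0$, $t_n\to t$ and $u_n\in\mathcal S_{\ve_n,t_n}$. Then there is a $t$-balanced configuration $(a_j,d_j)$, with $\sum d_j=d$ and $Z:=\{a_1,\dots,a_k\}\subset\D_r$, such that, along a subsequence:

(i) $V_{\ve_n,t_n}(u_n)\rightharpoonup\sum d_j^2\delta_{a_j}$ as measures on $\overline\D$. In particular, $P_{\ve_n,t_n}(u_n)\to\sum d_j^2$.

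(ii) $|u_n|\to1$ uniformly on compact subsets of $\overline\D\setminus Z$.

(iii) $u_n\to cB/|B|$ in $H^1_{loc}(\overline\D\setminus Z)$, for some $c\in\so$.
\end{proposition}

\begin{proof}
We write $V_n,\rho_n,\eta_n,\sigma_n,h_n,J_n$ for the quantities associated with $u_n$, and we pass to subsequences without relabeling. We may assume that $V_n\rightharpoonup V_*$ as measures on $\overline\D$.

Let $Z\subset\overline\D_r$ be the set of the points each of whose neighborhoods meets $\{\rho_n<1/2\}$ for infinitely many $n$. By Lemma \ref{basic} (ii), every point of $Z$ is an atom of $V_*$ of mass at least $c_2$. Thus $Z=\{a_1,\dots,a_k\}$ is finite, and $\beta_j:=V_*(\{a_j\})>0$. On each compact subset of $O:=\overline\D\setminus Z$, we have $\rho_n\ge1/2$ for large $n$. By Lemma \ref{lh}, $|\na h_n|^2$ is then bounded in $L^q_{loc}(O)$. Finally, since $\int w_{t_n}\eta_n^2\le2\pi N\ve_n^2$ and $0\le\eta_n\le1$, we have
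\begin{equation}\label{Ls}
\eta_n\to0\ \text{ and }\ \sigma_n\to1\quad\text{in }L^s(\D),\ \forall\,s<\infty .
\end{equation}

\step1 Convergence of the modulus.\\
Let $\chi$ be smooth and compactly supported in $O$; it need not vanish on $\so$. Multiplying \eqref{eqeta} by $\chi^2\eta_n$ and using \eqref{Ls}, we obtain
\[
\int|\na(\chi\eta_n)|^2+\frac3{4\ve_n^2}\int w_{t_n}\chi^2\eta_n^2\le8\int\chi^2|\na h_n|^2\eta_n+\int|\na\chi|^2\eta_n^2\to0 .
\]
Hence $\na\rho_n\to0$ in $L^2_{loc}(O)$, and $V_*=\sum\beta_j\delta_{a_j}$.

Next, we have $-\Delta\eta_n\le8|\na h_n|^2$ locally in $O$, and $\eta_n=0$ on $\so$. Let $K\subset O$ be compact. The interior and boundary local maximum principles \cite[Theorems 8.17 and 8.25]{giltru}, applied on discs of small radius $s$ centered in $K$, give
\[
\sup_K\eta_n\le C(K)\big(s^{-1}\|\eta_n\|_{L^2(\D)}+s^{2-2/q}\big)\quad\text{for large }n.
\]
Letting first $n\to\infty$ and then $s\to0$, we obtain (ii).

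\step2 Convergence of the phase.\\
By \eqref{Jdeg} and Lemma \ref{lh} (i), the degree of $u_n$ on a fixed small circle around $a_j$ is bounded. We may assume that it is a constant $d_j$, possibly zero at this stage. Since $J_n$ is bounded in $L^1$ and its support concentrates on $Z$, we have $J_n\rightharpoonup2\pi\sum d_j\delta_{a_j}$. Moreover, $\sum d_j=d$. Define $B$, $\Phi$ and $G$ by \eqref{BG}.

By \eqref{eqh} and \eqref{Ls}, every weak limit $h\in W_0^{1,p'}$ of $(h_n)$ satisfies $\Delta h=2\pi\sum d_j\delta_{a_j}$. Thus $h_n\to\Phi$ weakly in $W^{1,p'}$, and strongly in $L^2$. Locally in $O$ and for large $n$, we have
\[
\dv(\sigma_n\na(h_n-\Phi))=\dv((1-\sigma_n)\na\Phi),
\]
and $h_n-\Phi=0$ on $\so$. The Caccioppoli inequality implies that $h_n\to\Phi$ in $H^1_{loc}(O)$. In view of \eqref{gradu} and of Step 1, a subsequence of $(u_n)$ converges in $H^1_{loc}(O)$ to a unimodular map $u_*$ such that $\na u_*=iu_*\na^\perp\Phi$. The map $B/|B|$ satisfies the same equation and $O$ is connected, whence (iii).

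\step3 We have $\beta_j=d_j^2$, and the configuration is $t$-balanced.\\
Consider the Hopf differential $\omega_n:=4\,\p_zu_n\,\p_z\overline{u_n}$. By \eqref{Pt},
\[
\p_{\overline z}\omega_n=\Delta u_n\,\p_z\overline{u_n}+\p_zu_n\,\Delta\overline{u_n}=\frac{w_{t_n}}{2\ve_n^2}\,\p_z\big[(1-|u_n|^2)^2\big].
\]
Since $w_{t_n}=m_{t_n}\overline{m_{t_n}}$ with $m_{t_n}$ holomorphic, this may be rewritten as
\begin{equation}\label{hopf}
\p_{\overline z}\Big(\frac{\omega_n}{m_{t_n}}\Big)=\pi\,\p_z\Big(\frac{V_n}{m_{t_n}}\Big)\quad\text{in }\D.
\end{equation}
By (iii), we have $\omega_n\to-G^2$ in $L^1_{loc}(O)$. Let $\chi$ be a cutoff function supported in a small disc around $a_j$ and equal to $1$ near $a_j$, and let $\Psi$ be holomorphic. Testing \eqref{hopf} with $\chi\Psi$ and passing to the limit, we find that
\[
-\int\frac{G^2\Psi}{m_t}\,\p_{\overline z}\chi=\pi\beta_j\frac{\Psi'(a_j)}{m_t(a_j)},\quad\text{that is,}\quad\Res_{a_j}\frac{G^2\Psi}{m_t}=\beta_j\frac{\Psi'(a_j)}{m_t(a_j)}.
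\]
The choice $\Psi=z-a_j$ gives $\beta_j=d_j^2$. This proves (i), and shows that $d_j\ne0$. The choice $\Psi=1$ shows that the configuration is $t$-balanced. Finally, (i) implies that $\sum d_j^2\le N$, and so $Z\subset\D_r$ by Proposition \ref{conf}.
\end{proof}

\begin{corollary}\label{gap}
There exists $\ve_1>0$ such that, for $\ve<\ve_1$, $t\in[0,1]$ and $u\in\mathcal S_{\ve,t}$, we have
\[
|u|\ge3/4\ \text{ in }A\qquad\text{and}\qquad\dist(P_{\ve,t}(u),\Z)\le1/4 .
\]
\end{corollary}

\begin{proof}
Apply Proposition \ref{quant} to a sequence of counterexamples with $\ve_n\to0$. Since $Z\subset\D_r$, the set $A$ is a compact subset of $\overline\D\setminus Z$, and (i)--(ii) give a contradiction.
\end{proof}

\section{A degree which does not depend on the domain}\label{sfix}

We now write \eqref{Pt} as a fixed point problem in a linear space, in a way which removes the invariance under multiplication by unimodular constants. Consider the real Banach space
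\[
X:=W^{1,p}_0(\D;\C)\times\{\psi\in W^{1,p}(\D;\R);\ \Delta\psi=0,\ \psi(0)=0\},
\]
with the norm $\|(v,\psi)\|=\|\na v\|_{L^p}+\|\na\psi\|_{L^p}$. For $x=(v,\psi)\in X$, set
\[
U_x:=z^d+v,\qquad u_x:=e^{i\psi}U_x .
\]
On $\so$, the map $u_x$ has modulus one and degree $d$. We define $T_{\ve,t}(x):=(\widetilde v,\widetilde\psi)\in X$ by solving successively
\begin{equation}\label{T1}
\begin{cases}
-\Delta\widetilde v=2i\na\psi\cdot\na U_x-|\na\psi|^2U_x+\ve^{-2}w_t(1-|U_x|^2)U_x&\text{in }\D\\
\widetilde v=0&\text{on }\so
\end{cases}
\end{equation}
and
\begin{equation}\label{T2}
\Delta\widetilde\psi=0\ \text{ in }\D,\qquad\p_\nu\widetilde\psi=\gamma-z^d\wedge\p_\nu\widetilde v\ \text{ on }\so,\qquad\widetilde\psi(0)=0 .
\end{equation}
Here, the constant $\gamma$ is the average of $z^d\wedge\p_\nu\widetilde v$ over $\so$.

\begin{lemma}\label{op}
Fix $\ve\in(0,1]$.

(i) The map $(t,x)\mapsto T_{\ve,t}(x)$ is continuous from $[0,1]\times X$ into $X$, and sends bounded sets to relatively compact sets.

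(ii) If $T_{\ve,t}(x)=x$, then $u_x$ solves \eqref{Pt}.

(iii) There is some $R(\ve)$, independent of $t$, such that $\|x\|<R(\ve)$ whenever $u_x\in\mathcal S_{\ve,t}$.
\end{lemma}

\begin{proof}
(i) Since $p=2q$ and $W^{1,p}\subset L^\infty$, the right-hand side of \eqref{T1} is a continuous function of $(t,x)$ with values in $L^q$, bounded on bounded sets. By the $L^q$ theory of the Dirichlet and Neumann problems, the same is true of $\widetilde v\in W^{2,q}$, of $\p_\nu\widetilde v\in W^{1-1/q,q}(\so)$, and of $\widetilde\psi\in W^{2,q}$. We conclude by \eqref{emb}.

(ii) At a fixed point, $v$ and $\psi$ belong to $W^{2,q}$, and so does $u=u_x$. As $\psi$ and $z^d$ are harmonic, we have
\[
\Delta u=e^{i\psi}\big(\Delta v+2i\na\psi\cdot\na U_x-|\na\psi|^2U_x\big)=-\ve^{-2}w_t(1-|u|^2)u .
\]
On $\so$, we have $u\wedge\p_\nu u=\p_\nu\psi+z^d\wedge\p_\nu v=\gamma$. Finally, $2\pi\gamma=\int_\D u\wedge\Delta u=0$.

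(iii) In the annulus $A$, the map $u_x/z^d$ has modulus at least $1/2$ and degree zero. Thus $u_x/z^d=e^\phi$, with $\phi\in W^{1,p}(A;\C)$, and $\|\na\phi\|_{L^p(A)}\le C(\ve)$ by Lemma \ref{fixedeps}. On $\so$, the continuous function $\psi-\im\phi$ takes its values in $2\pi\Z$, and is therefore constant. It follows that the trace of $\psi$ is bounded in $W^{1-1/p,p}(\so)/\R$. Since $\psi$ is harmonic, $\na\psi$ is bounded in $L^p(\D)$. Hence $v=e^{-i\psi}u_x-z^d$ is bounded in $W^{1,p}(\D)$.
\end{proof}

Given an integer $L$ with $0\le L\le N-1$, and $R\ge R(\ve)$, we introduce the bounded open set
\[
\mathcal U_{\ve,t}^L:=\Big\{x\in X;\ \|x\|<R,\ \min_A|u_x|>\frac12,\ |P_{\ve,t}(u_x)-L|<\frac12\Big\}.
\]

\begin{proposition}\label{homot}
For $\ve<\ve_1$, the integer
\[
\mathfrak d(\ve,L):=\dls(\Id-T_{\ve,t},\mathcal U^L_{\ve,t})
\]
is well defined, and depends neither on $t\in[0,1]$ nor on $R\ge R(\ve)$.
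\end{proposition}

\begin{proof}
The quantities $\min_A|u_x|$ and $P_{\ve,t}(u_x)$ are continuous in $(t,x)$. Hence $\mathcal U:=\{(t,x);\ x\in\mathcal U^L_{\ve,t}\}$ is a bounded, relatively open subset of $[0,1]\times X$. Let $(t,x)\in\overline{\mathcal U}$ satisfy $T_{\ve,t}(x)=x$. By Lemma \ref{op} (ii), we have $u_x\in\mathcal S_{\ve,t}$. Lemma \ref{op} (iii) and Corollary \ref{gap} then yield
\[
\|x\|<R(\ve),\qquad\min_A|u_x|\ge3/4,\qquad|P_{\ve,t}(u_x)-L|\le1/4 .
\]
Thus there is no fixed point on the relative boundary of $\mathcal U$. The conclusion follows from the homotopy invariance of the degree (with variable domain) and from excision.
\end{proof}

\section{In the disc, only the radial solutions count}\label{srad}

\begin{proposition}\label{count}
There exists $\ve_0\in(0,\ve_1]$ such that, for $\ve<\ve_0$ and $0\le L\le N-1$,
\[
\mathfrak d(\ve,L)=\begin{cases}1,&\text{if }L=d^2\\0,&\text{otherwise.}\end{cases}
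\]
\end{proposition}

\begin{proof}
We compute the degree at $t=0$, where $w_0=1$. We write $T=T_{\ve,0}$ and $P=P_{\ve,0}$.

\step1 Reduction to radial maps.\\
The formula
\[
\mathcal R_\alpha(v,\psi):=\big(e^{-id\alpha}v(e^{i\alpha}\,\cdot),\ \psi(e^{i\alpha}\,\cdot)\big),\quad\alpha\in\R/2\pi\Z,
\]
defines a strongly continuous action of the circle on $X$ by linear isometries. Since $e^{-id\alpha}(e^{i\alpha}z)^d=z^d$, the operator $T$ commutes with this action, and $\mathcal U^L_{\ve,0}$ is invariant. Let $X_0$ be the space of the invariant vectors. A radial harmonic function vanishing at the origin is zero. Hence $x=(v,\psi)$ is in $X_0$ if and only if $\psi=0$ and
\begin{equation}\label{radial}
u_x(se^{i\theta})=y(s)e^{id\theta},\quad\text{with }y:[0,1]\to\C,\ y(0)=0,\ y(1)=1 .
\end{equation}
By Lemma \ref{equiv} in the Appendix,
\begin{equation}\label{reduc}
\mathfrak d(\ve,L)=\dls(\Id-T|_{X_0},\ \mathcal U^L_{\ve,0}\cap X_0).
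\end{equation}

\step2 The degree of $\Id-T|_{X_0}$ in large balls of $X_0$ is $1$.\\
Let $x\in X_0$ and $\lambda\in[0,1]$ be such that $x=\lambda T(x)$. Then $u=u_x$ solves $-\Delta u=\lambda\ve^{-2}(1-|u|^2)u$ in $\D$, with $u=z^d$ on $\so$. By the maximum principle, $|u|\le1$. Therefore $\|x\|\le C(\ve)$, and the claim follows by homotopy invariance.

\step3 For small $\ve$, every fixed point $x\in X_0$ of $T$ satisfies $u_x\in\mathcal S_{\ve,0}$.\\
The map $u_x$ is smooth in $\overline\D$, and the function $y$ in \eqref{radial} satisfies $|y|\le1$ and
\[
y''+\frac{y'}s-\frac{d^2}{s^2}y+\frac1{\ve^2}(1-|y|^2)y=0 .
\]
Taking the real scalar product with $2s^2y'$ and integrating, we obtain
\begin{equation}\label{poho}
s^2|y'(s)|^2+\frac1{\ve^2}\int_0^s\tau(1-|y(\tau)|^2)^2\,d\tau=d^2|y(s)|^2+\frac{s^2}{2\ve^2}(1-|y(s)|^2)^2 .
\end{equation}
For $s=1$, this reads $P(u_x)=d^2-|y'(1)|^2$, so that $P(u_x)\le d^2\le N$. Identity \eqref{poho} also shows that $|y'|\le C/\ve$ in $[r,1]$. If $|y|<1/2$ somewhere in $[r,1]$, then $|y|\le3/4$ on a subinterval of $[r,1]$ of length $c\ve$, and so $P(u_x)\ge c'/\ve$. This is impossible for small $\ve$. Hence $|u_x|\ge1/2$ in $A$.

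\step4 Conclusion.\\
Let $\ve_n\to0$, and let $x_n\in X_0$ be fixed points of $T_{\ve_n,0}$. By Step 3, Proposition \ref{quant} applies to $u_{x_n}$. The limiting measure $\sum d_j^2\delta_{a_j}$ is invariant under rotations. Thus $k=1$, $a_1=0$, $d_1=d$, and $P_{\ve_n,0}(u_{x_n})\to d^2$.

Combining this fact with Corollary \ref{gap} and Lemma \ref{op} (iii), we see that, for small $\ve$, all the fixed points of $T$ in $X_0$ belong to $\mathcal U^{d^2}_{\ve,0}$. Consequently, none of them belongs to $\mathcal U^L_{\ve,0}$ if $L\ne d^2$. The result follows from \eqref{reduc}, Step 2 and excision.
\end{proof}

\section{Existence of critical points in every degree}\label{sproof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{asym}]
Take $N=d^2+1$ and $L=d^2$, and let $\ve<\ve_0$. By Propositions \ref{homot} and \ref{count},
\[
\dls(\Id-T_{\ve,1},\mathcal U^{d^2}_{\ve,1})=1 .
\]
Hence $T_{\ve,1}$ has a fixed point $x_\ve\in\mathcal U^{d^2}_{\ve,1}$. By Lemma \ref{op} (ii), we have $u_{x_\ve}\in\mathcal S_{\ve,1}$. Therefore $u_\ve:=u_{x_\ve}\circ f^{-1}\in\mathcal E_d\cap C(\overline\Om)$ is a critical point of $E_\ve$. This proves Theorem \ref{main}.

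Given $\ve_n\to0$, apply Proposition \ref{quant} to the maps $u_{x_{\ve_n}}$, with $t_n=1$. The limiting configuration is a critical point of $\widehat W_1$, by \eqref{gradW}. The integer $\sum d_j^2$ is at distance at most $1/2$ from $d^2$, and so equals $d^2$. Since the sequence $(\ve_n)$ is arbitrary, we find that $P_{\ve,1}(u_{x_\ve})\to d^2$ and that $|u_{x_\ve}|\to1$ uniformly in $A$. Theorem \ref{asym} follows by composing with $f^{-1}$ and using the conformal invariance of the Dirichlet integral.
\end{proof}

\begin{remark}\label{rdisc}
For solutions whose vortices stay away from the boundary, the level $d^2$ in Theorem \ref{asym} cannot be lowered in general. Indeed, let $\Om=\D$ and consider a $0$-balanced configuration of total degree $d$. On $\so$, the function $zG=\p_\nu\Phi$ is real and has average $d$. The residue of $zG^2$ at $a_j$ is $d_j^2$. Hence
\[
\sum_jd_j^2=\frac1{2\pi i}\int_{\so}zG^2\,dz=\frac1{2\pi}\int_{\so}(\p_\nu\Phi)^2\ge d^2,
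\]
with equality only if $G=d/z$. In particular, when $d\ge2$, a critical configuration of vortices of degrees $\pm1$ in the disc has more than $d^2$ points.
\end{remark}

\begin{remark}
Unlike the constructions in \cite{lm,rodiac}, our argument does not prescribe the limiting configuration. It does not tell whether the limit has a single vortex of degree $d$ or several vortices; in the latter case, the identity $\sum d_j^2=(\sum d_j)^2$ forces both signs to occur. Also, $\ve_0$ is obtained by compactness and depends on $d$. We do not know whether $\mathcal E_d$ contains a critical point of $E_\ve$ for every $\ve>0$.
\end{remark}

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{theorem}{0}
\setcounter{equation}{0}

The following formula is known; see \cite{imv} and the references therein. We include a proof of the version used above.

\begin{lemma}\label{equiv}
Let $(\mathcal R_\alpha)$ be a strongly continuous action of the circle on a real Banach space $X$ by linear isometries, and let $X_0$ be the space of the invariant vectors. Let $\mathcal U\subset X$ be bounded, open and invariant. Let $T:\overline{\mathcal U}\to X$ be a compact equivariant map without fixed points on $\p\mathcal U$. Then
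\[
\dls(\Id-T,\mathcal U)=\dls(\Id-T|_{X_0},\ \mathcal U\cap X_0).
\]
\end{lemma}

\begin{proof}
{\it Step 1.} Reduction to finite dimension.\\
Let $\delta:=\inf_{\p\mathcal U}\|x-T(x)\|>0$. Every $x\in X$ is the limit of the averages of $\mathcal R_\alpha x$ against the Fej\'er kernels, and each of these averages lies in a finite dimensional invariant subspace. Thus $T(\overline{\mathcal U})$ has a finite $\delta/2$-net contained in a finite dimensional invariant subspace $Y$. The Schauder projection provides a bounded continuous map $T':\overline{\mathcal U}\to Y$ such that $\|T-T'\|\le\delta/2$. Replacing $T'$ by the average of the maps $\mathcal R_{-\alpha}T'\mathcal R_\alpha$, we may assume that $T'$ is equivariant.

The two degrees in the statement are then the Brouwer degrees of $F:=\Id-T'$ in $\mathcal U\cap Y$ and in $\mathcal U\cap Y_0$, where $Y_0:=Y\cap X_0$. After extending, smoothing and averaging, we may assume that $F:Y\to Y$ is smooth and equivariant. In particular, $F(Y_0)\subset Y_0$.

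\step2 Contribution of $Y_0$.\\
Endow $Y$ with an invariant scalar product, and write $x=x_0+x_1\in Y_0\oplus Y_0^\perp$. Let $\chi\in C_c^\infty(\R;[0,1])$ be equal to $1$ in $[-1,1]$, and set
\[
F_s(x):=F(x)+\chi(|x_1|/s)\big(F(x_0)+x_1-F(x)\big).
\]
The map $F_s$ is smooth and equivariant, and $F_s\to F$ uniformly on bounded sets as $s\to0$. We fix a small $s$, so that $F_s$ and $F$ have the same degree in $\mathcal U\cap Y$. For $|x_1|\le s$, we have $F_s(x)=F(x_0)+x_1$. The zeros of $F_s$ in this region lie in $Y_0$, and their contribution is the degree of $F|_{Y_0}$ in $\mathcal U\cap Y_0$. It remains to prove that the degree $\kappa$ of $F_s$ in $\mathcal U':=\{x\in\mathcal U\cap Y;\ |x_1|>s/2\}$ is zero.

\step3 The other zeros do not contribute.\\
The space $Y_0^\perp$ is a sum of planes, on each of which $\mathcal R_\alpha$ is a rotation of angle $n_j\alpha$, with $n_j\ge1$. Let $n>\max n_j$ be a prime. The subgroup $\Z_n$ of the circle acts freely on $Y\setminus Y_0$. Given $x\in\overline{\mathcal U'}$ and $y\in Y$, by symmetrizing a bump function we obtain a smooth $\Z_n$-equivariant map $Y\to Y$ which takes the value $y$ at $x$. By compactness, there are finitely many such maps $H_l$ whose values span $Y$ at each point of $\overline{\mathcal U'}$.

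By the parametric Sard theorem, there are arbitrarily small $\lambda_l$ such that $0$ is a regular value of $F_s+\sum\lambda_lH_l$ in $\mathcal U'$. The zeros of this map form orbits of cardinality $n$, and its Jacobian determinant is constant on each orbit. Hence $n$ divides $\kappa$. Since $n$ is an arbitrary large prime, $\kappa=0$.
\end{proof}

\end{document}
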